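# Torsion of modular Jacobians over cyclotomic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Manin–Drinfeld theorem says that cuspidal divisor classes on a modular curve are torsion. We prove a converse over every cyclotomic field, including $\mathbb Q^{\rm ab}$, for a family of Jacobians containing $J_1(N)$ and $J(N)$. The torsion subgroup modulo the classes of rational cuspidal divisors is always killed by 4. For odd $N$ we determine this quotient exactly. Over $\mathbb Q^{\rm ab}$ it is $(\mathbb Z/2)^{2^{s-1}-s}$, where $s$ is the number of primes dividing $N$.

## 1. Introduction

Merel [Me] and Banerjee–Krishnamoorthy [BK] made the Manin–Drinfeld theorem explicit at levels $p$ and $pq$. They computed Eisenstein elements, the modular symbols that record the periods of modular units. Reducing these periods modulo $n$ gives cohomology classes, and torsion points of the Jacobian, defined over cyclotomic fields. We ask whether all cyclotomic torsion arises in this way.

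Let $N\ge4$, $d\mid N$, $d\mid M$ and $L=\mathbb Q(\zeta_M)$. We allow $M=\infty$, meaning $L=\mathbb Q^{\rm ab}$ and $\gcd(M,N)=N$. Let $X_1(d,N)$ be the modular curve over $L$ classifying elliptic curves with independent points of orders $d$ and $N$ and fixed Weil pairing. Its Jacobian $J_1(d,N)$ is $J_1(N)$ for $d=1$ and $J(N)$ for $d=N$. Let $C_L$ be the group of classes of $L$-rational cuspidal divisors of degree zero, and put
$$\mathcal T=J_1(d,N)(L)_{\rm tors}/C_L .$$

**Previous results.** Mazur [Ma] proved Ogg's conjecture that $J_0(p)(\mathbb Q)_{\rm tors}$ is cuspidal. After partial results of Ohta [Oh], Yoo [Yo] and others, Najman, Nie, Wei, Zhu and Zou [NNWZZ] recently proved the same over $\mathbb Q$ for all $J_0(N)$ and $J_1(N)$.

Over cyclotomic fields, the best general result I know is [NNWZZ, Theorem 1.7]: if $M\mid N$, then $\mathcal T$ has no $\ell$-torsion for $\ell\nmid M\varphi(M)$. They also find non-cuspidal points of order 2 at level $2p$ for $p\equiv7\pmod 8$. The restriction on $\ell$ eventually excludes every prime as the field grows.

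Over $\mathbb Q^{\rm ab}$ the torsion is finite by Ribet [Ri]. Ozeki and Yoshida [OY] compute it for $J_0(p)$ for twelve primes $p$, and report that Ribet has announced the answer for all $J_0(p)$.

**Theorem 1.**

1. *For all $d,N,M$ as above, $4\mathcal T=0$. In particular, every $L$-rational torsion point of odd order is the class of an $L$-rational cuspidal divisor.*
2. *Let $N$ be odd, and let $s$ be the number of primes dividing $\gcd(M,N)$. Then*
$$\mathcal T\cong(\mathbb Z/2)^{\binom s3+\binom s5+\binom s7+\cdots}.$$
*A torsion point with nonzero image in $\mathcal T$ does not become cuspidal on any congruence cover, even over $\overline{\mathbb Q}$.*

**Corollary 2.**

(a) *For odd $N$, the torsion of $J(N)$ or $J_1(N)$ over $\mathbb Q^{\rm ab}$ equals the cuspidal group if and only if $N$ has at most two prime factors. For $N=105$ the index is 2. For a prime $p\ge5$,*
$$\#J_1(p)(\mathbb Q^{\rm ab})_{\rm tors}=\Big(p\prod_{\chi}\tfrac14B_{2,\chi}\Big)^2,$$
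*where $\chi$ runs over the nontrivial even characters modulo $p$.*

(b) *If $P$ is a $\mathbb Q^{\rm ab}$-rational torsion point on the Jacobian of any modular curve of level $N$, then $4P$ pulls back to a cuspidal class on $X(N)$.*

(c) *Let $\mathcal F$ be the field of modular functions of all levels with cyclotomic coefficients. Every abelian extension of $\mathcal F$ of odd degree that is unramified away from the cusps is generated by roots of modular units (constants included). This fails for quadratic extensions.*

For even $N$ we do not determine $\mathcal T$ beyond the bound in part 1. The case $L=\mathbb Q$ of Theorem 1 is contained in [NNWZZ].

**Method.** We apply the unbounded denominators theorem and the Eichler–Shimura relation to product expansions. These two ideas appear in [NNWZZ], although we use none of its results. The new step is to treat all levels at once, as a representation of adelic $\mathrm{GL}_2$, and compare it with the universal distribution. Product expansions play the role of a Kirillov model. The obstruction to the comparison at $\ell$ is a central extension of $\mathrm{SL}_2(\mathbb Q_\ell)$. It vanishes for odd $\ell$ and has order at most 2 for $\ell=2$. The non-cuspidal points come from the sign cohomology of the distribution, studied by Sinnott, Kubert [Ku] and Anderson [An].

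## 2. Preliminaries

Write $e(x)=e^{2\pi ix}$, $q^r=e(r\tau)$ for $\tau$ in the upper half plane $\mathfrak H$, and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let $\mathbb A$ be the finite adeles, and put
$$\mathbf G=\mathrm{GL}_2(\mathbb A),\qquad G=\mathrm{SL}_2(\mathbb A)=G_\ell\times G^\ell,\qquad G_\ell=\mathrm{SL}_2(\mathbb Q_\ell).$$
Let $U_\ell\subset G_\ell$ be the upper unipotent subgroup. Groups act on the right with open stabilizers, and cohomology uses locally constant cochains.

### Quoted results

**(F1)** [Sh, Ch. 6], [KM]. Let $\mathcal F_m$ be the field of modular functions of level $m$ with coefficients in $\mathbb Q(\zeta_m)$. The group $\mathbf G$ acts on $\mathcal F=\bigcup\mathcal F_m$. The subgroup $\mathrm{GL}_2^+(\mathbb Q)$ acts by substitution, and $\sigma_a=\mathrm{diag}(1,a)$, for $a\in\hat{\mathbb Z}^\times$, acts on coefficients by $\zeta\mapsto\zeta^a$. The fixed field of the principal congruence subgroup of level $m$ in $\mathrm{GL}_2(\hat{\mathbb Z})$ is $\mathcal F_m$.

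Elements of $\mathcal F$ holomorphic on $\mathfrak H$ have bounded denominators. For $m\ge3$, the curve $X(m)$ with its cusps has good reduction away from $m$, compatibly with $q$-expansions.

**(F2)** [KL, Ch. 2]. A *unit* is a modular function without zeros or poles on $\mathfrak H$. For $0\ne v=(a,b)\in(\mathbb Q/\mathbb Z)^2$, with $0\le a<1$, the Siegel function
$$g_v=q^{(a^2-a+1/6)/2}\prod_{0<r\equiv a}(1-e(b)q^r)\prod_{0<r\equiv-a}(1-e(-b)q^r)$$
is a unit in $\mathcal F$. For $\gamma\in\mathrm{SL}_2(\mathbb Z)$, the function $g_v\circ\gamma$ is a constant multiple of $g_{v\gamma}$. Every unit has a positive power in the group generated by constants and Siegel functions.

**(F3)** [CDT, Theorem 1.0.1 and Remark 6.3.1]. Consider a modular form of integral weight for a finite index subgroup of $\mathrm{SL}_2(\mathbb Z)$, holomorphic on $\mathfrak H$ and meromorphic at the cusps. If its coefficients lie in a number field and have bounded denominators, it is modular for a congruence subgroup.

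**(F4)** The group $G_\ell$ is perfect and is generated by the conjugates of $U_\ell$. It is the amalgam of the stabilizers of two adjacent lattices (Ihara; see [Se, II.1.4]). Its universal topological central extension has kernel $\mu(\mathbb Q_\ell)$, the group of roots of unity in $\mathbb Q_\ell$ [Mo]. Thus $H^2(G_\ell,D)=\mathrm{Hom}(\mu(\mathbb Q_\ell),D)$ for a countable trivial module $D$.

**(F5)** For primes $p\ne\ell$, the group $H^i(\mathrm{SL}_2(\mathbb Z/\ell^a),\mathbb Q_p/\mathbb Z_p)$ is zero for $i=1,2$ and cyclic for $i=3$. Indeed, the abelianization is an $\ell$-group and the Sylow $p$-subgroups are cyclic or generalized quaternion [Br, VI.9]. Also, the Schur multiplier of $\mathrm{SL}_2(\mathbb Z/m)$ has order at most 2 for every $m$ [Be].

We often use the following consequence of perfectness, for any of the groups $G_\ell,G^\ell,G$.

**(P)** If $y(g-1)(g'-1)=0$ for all $g,g'$ in the group, then $y$ is invariant.

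This holds because $g\mapsto y(g-1)$ is then a continuous homomorphism to a discrete abelian group.

### The curves

Let $H=\prod H_\ell\subset\mathrm{GL}_2(\hat{\mathbb Z})$ consist of the matrices that fix $(1/N,0)$ and $(0,1/d)$ in $(\mathbb Q/\mathbb Z)^2$ and have determinant $1$ modulo $M$ (equal to $1$ if $M=\infty$). Put $\Gamma=H\cap\mathrm{SL}_2(\mathbb Z)$. This group is torsion-free, and $H$ is generated by its closure $\hat\Gamma$ and the $\sigma_a$ with $a\equiv1\pmod M$. The function field of $X_1(d,N)$ is $\mathcal F^H$, the field of $\Gamma$-invariant functions with coefficients in $L$.

**Lemma 3.** *For any $d\mid N$, including $N\le 3$, the group $\hat\Gamma$ is topologically generated by the unipotent matrices*
$$A=\begin{pmatrix}1&N\\0&1\end{pmatrix},\quad B=\begin{pmatrix}1&0\\-d&1\end{pmatrix},\quad C=\begin{pmatrix}1-N&N\\-N&1+N\end{pmatrix}.$$
*The closed subgroup generated by $A$ and $B$ is normal, with cyclic quotient of order $d$.*

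*Proof.* The upper left entry defines a homomorphism to $(1+N\mathbb Z)/(1+dN\mathbb Z)\cong\mathbb Z/d$, taking $C$ to a generator. We show, one prime $\ell$ at a time, that $A$ and $B$ generate its kernel. For $\ell\nmid N$, elementary matrices generate $\mathrm{SL}_2(\mathbb Z_\ell)$. For $\ell\mid N$, multiply a kernel element on the left by $\ell$-adic powers of $B$, $A$, $B$ in turn. We can make its lower left entry $d$, then its upper left entry $1$, then its lower left entry $0$. What remains is a power of $A$. ∎

### Kummer classes

For a subfield $F\subset\overline{\mathbb Q}\mathcal F$, let
$$W(F)\subset (F^\times/\text{constants})\otimes\mathbb Q/\mathbb Z$$
consist of the classes $f\otimes\frac1n$ such that $n$ divides the order of $f$ at every point of $\mathfrak H$. Such a class is zero exactly when $f$ is a constant times an $n$-th power in $F$.

Put $W=W(\mathcal F)$ and $W_H=W(\mathcal F^H)$. Let $W_0$ and $W_{H,0}$ be the subgroups represented by units of the respective fields. Both are divisible.

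Let $Y$ be the complement of the cusps in $X_1(d,N)$. The cusp $\infty$ is $L$-rational, so $\mathrm{Pic}(Y)=J_1(d,N)(L)/C_L$. Since $C_L$ is finite, the map $f\otimes\frac1n\mapsto[\frac1n\operatorname{div}f]$ gives
$$\mathcal T=\mathrm{Pic}(Y)_{\rm tors}\cong W_H/W_{H,0}.\tag{1}$$

Put $\overline W=W(\overline{\mathbb Q}\mathcal F)$. For a torsion-free congruence subgroup $\Gamma'$, define $\overline W_{\Gamma'}$ using the $\Gamma'$-invariant functions in $\overline{\mathbb Q}\mathcal F$. Kummer theory gives
$$\overline W_{\Gamma'}=H^1_{\text{ét}}(Y_{\Gamma',\overline{\mathbb Q}},\mathbb Q/\mathbb Z(1))=\mathrm{Hom}(\Gamma',\mu_\infty),$$
where $f\otimes\frac1n$ corresponds to the character of $f^{1/n}$. The direct limit of these groups is $\overline W$.

Galois groups act on coefficients. The functions with leading coefficient 1 form a Galois-stable direct factor of the multiplicative group. Hilbert's Theorem 90 therefore gives
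$$W_H=\overline W_\Gamma^{\,\mathrm{Gal}(\overline{\mathbb Q}/L)},\qquad W=\overline W^{\,\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q^{\rm ab})}.\tag{2}$$

## 3. The universal distribution

Let $\mathcal S=C_c^\infty(\mathbb A^2,\mathbb Z)$, with $(Fg)(v)=F(vg^{-1})$ for $g\in\mathbf G$. Take coinvariants under the scalars $\mathbb Q_{>0}$ and put
$$\mathbb U=\mathcal S_{\mathbb Q_{>0}}\otimes\mathbb Q/\mathbb Z .$$
Let $[v]$ be the characteristic function of $v+\hat{\mathbb Z}^2$. Then $\mathbb U=\mathbb U^0\oplus(\mathbb Q/\mathbb Z)[0]$, where $\mathbb U^0$ is the kernel of evaluation at $0$. Write $\iota$ for the scalar $-1$, and $\hat H^i(-)$ for Tate cohomology of $\{1,\iota\}$. For a product $H'$ of closed subgroups $H'_\ell\subset\mathrm{GL}_2(\mathbb Z_\ell)$, put $\mathbb U_{H'}=(\mathcal S^{H'})_{\mathbb Q_{>0}}\otimes\mathbb Q/\mathbb Z$.

Let $\mathcal S_\ell=C_c^\infty(\mathbb Q_\ell^2,\mathbb Z)$. The sets $\ell^k\mathbb Z_\ell^2\setminus\ell^{k+1}\mathbb Z_\ell^2$ are the *shells*. A function is *radial* if it is constant on each shell.

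**Lemma 4.** *For any set $\Sigma$ of primes, the restricted tensor product $\bigotimes'_{\ell\in\Sigma}\mathcal S_\ell^{H'_\ell}$ is free over the group ring of $\langle\Sigma\rangle\subset\mathbb Q_{>0}$.*

*Proof.* The radial functions have basis $1_{\ell^k\mathbb Z_\ell^2}$, $k\in\mathbb Z$. The quotient of $\mathcal S_\ell^{H'_\ell}$ by them is the direct sum, over shells, of the invariant functions on the shell modulo constants. Both groups are $\mathbb Z$-graded and free abelian, and a scalar $x$ shifts degrees by $v_\ell(x)$.

Filter the tensor product by the number of non-radial factors. Each successive quotient is a free abelian group graded by $\langle\Sigma\rangle$, with this group translating the degrees. So each quotient is a free module. ∎

Fix $\ell$ and suppose $H'_\ell=1$. Let $\mathbb M$ be the coinvariants of $\mathcal S^{H'}\otimes\mathbb Q/\mathbb Z$ under the primes other than $\ell$. Define $D$ in the same way, omitting the factor $\mathcal S_\ell$. By Lemma 4, $D$ is a sum of copies of $\mathbb Q/\mathbb Z$, and a choice of basis gives
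$$\mathbb M\cong C_c^\infty(\mathbb Q_\ell^2,D).$$
This respects the action of $\mathrm{GL}_2(\mathbb Q_\ell)$, multiplication by radial functions, and evaluation at $0$.

The scalar $\ell\in\mathbb Q_{>0}$ acts by an operator $t$ that takes functions supported in $\ell^k\mathbb Z_\ell^2$ to functions supported in $\ell^{k+1}\mathbb Z_\ell^2$. Hence we have an exact sequence
$$0\to\mathbb M\xrightarrow{1-t}\mathbb M\to\mathbb U_{H'}\to0.\tag{3}$$

Call a closed subgroup of $\mathrm{GL}_2(\mathbb Z_\ell)$ *good* if it is topologically generated by elements that each fix a nonzero vector. By Lemma 3, every $H_\ell$ is good.

**Lemma 5.** *If $K$ is good, then $\mathbb M^K/(1-t)\mathbb M^K\cong(\mathbb U_{H'})^K$. Consequently $\mathbb U^H=\mathbb U_H$ and $\mathbb U^{\mathrm{SL}_2(\hat{\mathbb Z})}=(\mathbb Q/\mathbb Z)[0]$. For $H'=1$ we have $\mathbb U^{\mathrm{SL}_2(\mathbb Z_\ell)}\cong D$.*

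*Proof.* Injectivity follows from (3). For surjectivity, suppose $Fk-F=(1-t)c_k$ for all $k\in K$. Then $c$ is a cocycle with finitely many values. The sum $\widetilde F=\sum_{j\ge0}t^jF$ is finite on each shell, and $c_k=\widetilde Fk-\widetilde F$ away from $0$.

If $k$ fixes $v\neq0$, then $c_k(\ell^jv)=0$ for all $j$, so $c_k(0)=0$. Since $K$ is good, the homomorphism $k\mapsto c_k(0)$ vanishes. So all $c_k$ vanish on a single ball $\ell^j\mathbb Z_\ell^2$. Let $F_1$ be zero on this ball and equal to $\widetilde F$ outside it. Then $c_k=F_1k-F_1$, and $F-(1-t)F_1$ is invariant.

This says that $\mathbb U_{H'\times K}=(\mathbb U_{H'})^K$. It follows that $\mathbb U$ is the increasing union of the groups $\mathbb U_{H'}$ with $H'=\prod_{\ell\notin\Sigma}\mathrm{GL}_2(\mathbb Z_\ell)$ and $\Sigma$ finite. Taking invariants one prime at a time gives the next two assertions. The last follows from $\mathbb M^{\mathrm{SL}_2(\mathbb Z_\ell)}=\bigoplus_jt^j(1_{\mathbb Z_\ell^2}\otimes D)$. ∎

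From now on $\mathbb M$ and $D$ refer to $H'=1$. Let $S$ be the set of primes dividing $\gcd(M,N)$.

**Lemma 6.**

(a) *$G$ acts trivially on $\hat H^*(\mathbb U)$, and $G^\ell$ acts trivially on $\hat H^*(D)$.*

(b) *If $N$ is odd, then $\hat H^0(\mathbb U^H)\cong\bigoplus_{k\text{ odd}}\Lambda^k\mathbb F_2^S$, and this group injects into $\hat H^0(\mathbb U)$. Each class has a representative fixed by $\mathrm{GL}_2(\mathbb Z_\ell)$ for all $\ell\notin S$.*

*Proof.* (a) For finite $\Sigma$, Lemma 4 shows that the Koszul complex $\mathcal S\otimes\Lambda^\bullet\mathbb Z^\Sigma$ resolves $\mathcal S_{\langle\Sigma\rangle}$. Evaluation at $0$ maps it onto $\Lambda^\bullet\mathbb Z^\Sigma$ with zero differential. The terms of the kernel are induced modules for $\{1,\iota\}$, because $\iota$ acts freely on $\mathbb A^2\setminus0$. Thus
$$\hat H^i(\mathcal S_{\langle\Sigma\rangle}\otimes\mathbb Q/\mathbb Z)=\bigoplus_k\hat H^{i+k}(\mathbb Q/\mathbb Z)\otimes\Lambda^k\mathbb Z^\Sigma=\bigoplus_{i+k\text{ odd}}\Lambda^k\mathbb F_2^\Sigma ,$$
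with trivial $G$-action. Now pass to the limit over $\Sigma$. For $D$, omit the prime $\ell$ throughout.

(b) A factor of radial functions at $\ell$ cancels against the coinvariants under $\ell$. So $\mathbb U_H$ is computed by the Koszul complex of $\bigotimes_{\ell\mid N}\mathcal S_\ell^{H_\ell}$ for the primes dividing $N$.

Suppose $\ell\mid N$ and $\ell\nmid M$. Among primitive vectors $(x,y)$, those with $y$ a unit form one $H_\ell$-orbit. On every other orbit, $x\bmod\ell$ is constant and nonzero. So each shell has exactly one $\iota$-stable orbit, and $\mathcal S_\ell^{H_\ell}$ modulo radial functions is free over $\mathbb Z[\iota]$. We may therefore replace $H_\ell$ by $\mathrm{GL}_2(\mathbb Z_\ell)$ without changing Tate cohomology.

Only the primes of $S$ remain, and at these $H_\ell$ is a pro-$\ell$ group. After tensoring with $\mathbb Z_{(2)}$, the invariant functions vanishing at $0$ are therefore a direct summand of an induced module. The computation in (a) applies with $\Sigma=S$. The map to $\hat H^0(\mathbb U)$ is the natural inclusion of exterior powers. ∎

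By (a), if $u\in\mathbb U$ is fixed by $\iota$ and $g\in G$, then
$$ug-u\in(1+\iota)\mathbb U\cap\mathbb U^0=(1+\iota)\mathbb U^0.\tag{4}$$

Choose a strictly decreasing chain of lattices $\Lambda_j\subset\mathbb Q_\ell^2$ with $\Lambda_0=\mathbb Z_\ell^2$ and $\Lambda_{j+2}=\ell\Lambda_j$. Let $K_j\subset\widetilde K_j$ be the stabilizers of $\Lambda_j$ in $G_\ell$ and in $\mathrm{GL}_2(\mathbb Q_\ell)$. Put $I=K_0\cap K_1$ and $\widetilde I=\widetilde K_0\cap\widetilde K_1$.

**Proposition 7.**

(a) *There is a $\mathbf G$-equivariant injection*
$$H^1(G_\ell,\mathbb U)\hookrightarrow H^2(G_\ell,D)=\mathrm{Hom}(\mu(\mathbb Q_\ell),D).$$

(b) *For $p\ne\ell$, we have $H^1(K_j,\mathbb U[p^\infty])=0$.*

(c) *Suppose a cocycle $G_\ell\to\mathbb U$ is the coboundary of $u_j$ on $K_j$ for $j=0,1$. If $\widetilde I$ fixes $u_0-u_1$, or if $\ell=2$, then the cocycle is a coboundary.*

*Proof.* Let $\mathbb M_0=C_c^\infty(\mathbb Q_\ell^2\setminus0,D)$, so that $\mathbb M/\mathbb M_0=D$. The $I$-orbits on nonzero vectors are the sets $O_j=\Lambda_j\setminus\Lambda_{j+1}$. The orbits of $K_0$ and $K_1$ are the sets $O_j\cup O_{j+1}$ with $j$ even and odd, respectively. Using the characteristic functions of the $\Lambda_j$, we see that
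$$\mathbb M^I=\mathbb M^{K_0}+\mathbb M^{K_1}.\tag{5}$$

In each of these three groups, the stabilizer of a nonzero vector is isomorphic to $\mathbb Z_\ell$. By Shapiro's lemma, each orbit contributes $D[\ell^\infty]$ to $H^1(-,\mathbb M_0)$ and nothing in higher degrees.

The stabilizer in $K_j$ of $v\in O_{j+1}$ lies in $I$, because $\Lambda_{j+1}=\mathbb Z_\ell v+\ell\Lambda_j$. For $v\in O_j$, the stabilizer meets $I$ in a subgroup of index $\ell$. So the restriction map
$$H^1(K_0,\mathbb M_0)\oplus H^1(K_1,\mathbb M_0)\to H^1(I,\mathbb M_0)$$
has the form $\alpha+\ell\beta$ with $\alpha$ an isomorphism. These groups are $\ell$-power torsion, so the map is bijective.

The Mayer–Vietoris sequence of $G_\ell=K_0*_IK_1$ now shows that $H^2(G_\ell,\mathbb M_0)=0$ and that $\mathbb M_0^I$ surjects onto $H^1(G_\ell,\mathbb M_0)$. By (5), the latter group maps to zero in $H^1(G_\ell,\mathbb M)$. Also $H^1(G_\ell,D)=0$. Hence $H^1(G_\ell,\mathbb M)=0$, and $H^2(G_\ell,\mathbb M)$ injects into $H^2(G_\ell,D)$. Part (a) follows from (3).

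For $p\neq\ell$, the $p$-parts of $H^i(K_j,\mathbb M_0)$ and $H^i(K_j,D)$ vanish for $i=1,2$, the latter by (F5). So (b) also follows from (3).

In (c), the element $u_0-u_1$ is always fixed by $I$. The group $\widetilde I$ is good, being generated by unipotents and the matrices $\mathrm{diag}(a,1)$ and $\mathrm{diag}(1,a)$. For $\ell=2$, the group $I$ is good by Lemma 3 with $(d,N)=(1,2)$. In either case, Lemma 5 and (5) give $u_0-u_1=w_0-w_1$ with $w_j\in\mathbb U^{K_j}$. The cocycle is then the coboundary of $u_0-w_0=u_1-w_1$. ∎

## 4. Product expansions

Let $\mathcal P_m=1+q^{1/m}\mathbb Z[\zeta_m][[q^{1/m}]]$ and $\mathcal P=\bigcup\mathcal P_m$. Put $\mathbb P=\mathcal P\otimes\mathbb Q/\mathbb Z$, written additively. Three kinds of *standard operators* act on these groups:

- $\sigma_a$, acting on coefficients;
- $V_k:q\mapsto q^k$, for $k\in\mathbb Q_{>0}$;
- $q^r\mapsto e(rx)q^r$, for $x\in\mathbb A$, using $\mathbb A/\hat{\mathbb Z}=\mathbb Q/\mathbb Z$.

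On expansions of elements of $\mathcal F$, these are the actions of $\sigma_a$, $\mathrm{diag}(k,1)$ and $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. For the last one, use the density of $\mathbb Q$ in $\mathbb A$.

Write $\langle r,b\rangle=1-e(b)q^r$. Let $\mathcal B\subset\mathbb Q/\mathbb Z$ consist of the $b$ whose $\ell$-primary component is represented in $[0,1-1/\ell)$ for every $\ell$. The $e(b)$ with $b\in\mathcal B$ and $mb=0$ form a basis of $\mathbb Z[\zeta_m]$. By successive approximation, every element of $\mathcal P_m$ is uniquely an infinite product of integer powers of the $\langle r,b\rangle$, with these $b$ and with $r\in\frac1m\mathbb Z_{>0}$. So an element of $\mathbb P$ is determined by its *exponents* $c(r,b)\in\mathbb Q/\mathbb Z$, for $r>0$ and $b\in\mathcal B$.

We need a rewriting rule.

**(R)** If $mb=0$, then $\langle r,b\rangle$ is a finite product of powers of factors $\langle kr,b'\rangle$ with $k\mid m$, $b'\in\mathcal B$ and $mb'=0$.

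To see this, suppose the $\ell$-component of $b$ is outside the allowed range, and solve
$$\prod_{j\bmod\ell}\langle r,b+j/\ell\rangle=\langle\ell r,\ell b\rangle$$
for $\langle r,b\rangle$. The other terms on the left have fewer disallowed components and order dividing that of $b$. The order of $\ell b$ is that of $b$ divided by $\ell$. Induction proves (R).

Define $h:\mathcal S\to\mathcal P$ by
$$h(F)=\prod_{a\in\mathbb Q_{>0}}\ \prod_{b\in\mathbb Q/k\mathbb Z}\Big(1-e\big((a\tau+b)/k\big)\Big)^{F(a,b)},$$
where $k\in\mathbb Q_{>0}$ is a period of $F$ in the second variable. The product identity above shows that $h(F)$ does not depend on $k$. The map $h$ is invariant under $\mathbb Q_{>0}$ and commutes with the standard operators.

**Lemma 8.** *The induced map $\mathbb U\to\mathbb P$ is injective. Moreover $\mathbb P^{U_\ell}=0$ for every $\ell$.*

*Proof.* Scale a function so that it has period 1 in the second variable. Then repeat the proof of (R) with the relation $\sum_j1_{b+j/\ell+\hat{\mathbb Z}}=1_{\ell^{-1}(\ell b+\hat{\mathbb Z})}$. This represents any element of $\mathbb U$ by a finite sum $\sum_{b\in\mathcal B}F_b\otimes1_{b+\hat{\mathbb Z}}$, with $F_b\in C_c^\infty(\mathbb A,\mathbb Q/\mathbb Z)$. Its image has exponents $F_b(r)$. Since $\mathbb Q_{>0}$ is dense in $\mathbb A$, these vanish only if all $F_b$ do.

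Given a nonzero element of $\mathbb P$, take the least $r$ with a nonzero exponent. The leading coefficient $\sum_be(b)\otimes c(r,b)$ is a nonzero element of some $\mathbb Z[\zeta_m]\otimes\mathbb Q/\mathbb Z$. Using $U_\ell$ we can multiply it by any root of unity $\xi$ of $\ell$-power order. For $\xi$ of large order, $1$ and $\xi$ are part of a basis over $\mathbb Z[\zeta_m]$, so the coefficient changes. ∎

We now regard $\mathbb U$ as a subgroup of $\mathbb P$.

If $F\in\mathcal S$ vanishes at $0$, then after scaling it is a combination of the $[v]$ with $v\ne0$. So there is a unit $g_F$ with expansion $q^rh((1+\iota)F)$ for some $r$. It is unique, since $q^r$ is modular only for $r=0$. Modulo constants, $F\mapsto g_F$ commutes with $\mathrm{SL}_2(\hat{\mathbb Z})$ by (F2), and with the standard operators by uniqueness. Together with rational scalars these generate $\mathbf G$, so the map is $\mathbf G$-equivariant.

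**Proposition 9.** *There is an injective homomorphism $\Phi:W\to\mathbb P$ commuting with the standard operators. It restricts to a $\mathbf G$-isomorphism $W_0\cong(1+\iota)\mathbb U^0$.*

*Proof.* Let $R_m=\mathbb Z[\zeta_m]((q^{1/m}))\otimes\mathbb Q$. It is a localization of the regular ring $\mathbb Z[\zeta_m][[q^{1/m}]]$, whose Picard group is that of $\mathbb Z[\zeta_m]$. So $R_m$ is normal and $\mathrm{Pic}(R_m)=0$.

We also have
$$R_m^\times=\mathbb Q(\zeta_m)^\times\times q^{\mathbb Z/m}\times\mathcal P_m .$$
Indeed, if a unit has leading term 1, then it and its inverse have Gauss norm at least 1 at every finite place. By multiplicativity both norms equal 1.

Let $f\otimes\frac1n\in W$, with $f\in\mathcal F_m$ and $m\ge3$. The coordinate ring of $Y(m)$ embeds in $R_m$, and $f$ generates the $n$-th power of an invertible fractional ideal. Hence
$$f=\psi^n\,c\,q^r\phi,\qquad \psi\in\mathrm{Frac}(R_m),\quad c\in\mathbb Q(\zeta_m)^\times,\quad\phi\in\mathcal P_m.$$
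By normality, $\phi$ is unique modulo $n$-th powers. Put $\Phi(f\otimes\frac1n)=\phi\otimes\frac1n$. This is a homomorphism commuting with the standard operators.

Suppose $\Phi(f\otimes\frac1n)=0$. Multiplying $f$ by an $n$-th power, we may assume it is holomorphic on $\mathfrak H$. For suitable $m$ we have $f=c\psi^n$, with $\psi\in R_m$ by normality. Then $\psi$ is the expansion of a holomorphic function on $\mathfrak H$, invariant under a subgroup of finite index and meromorphic at the cusps. By (F3), $\psi\in\mathcal F$. So the class is zero.

The last assertion follows from (F2) and $\Phi(g_F\otimes\frac1n)=(1+\iota)F\otimes\frac1n$. ∎

Say that $x\in W$ has *level* $m\ge3$ if $x=f\otimes\frac1n$ with $f\in\mathcal F_m$, $n\mid m$, and $\operatorname{div}f$ divisible by $n$ on all of $X(m)$. If $f\in\mathcal F_{m_0}$ with $m_0\ge3$, then $nm_0$ is a level, because $X(nm_0)\to X(m_0)$ has ramification index $n$ at the cusps.

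For $k\in(\mathbb Z/m)^\times$, let $x_k$ be the translate of $x$ by $\mathrm{diag}(k^{-1},1)\in\mathrm{GL}_2(\mathbb Z/m)$. Write $c_x$ for the exponents of $\Phi(x)$.

**Lemma 10.** *If $x$ has level $m$, then $c_x(kr,b)=c_{x_k}(r,b)$ for all $r\in\frac1m\mathbb Z_{>0}$ and all positive integers $k$ prime to $m$.*

*Proof.* It suffices to treat a prime $k=\ell$. Let $\sigma$ act on coefficients by $\zeta_m\mapsto\zeta_m^\ell$, let $V=V_\ell$, and put
$$\mathrm{Nm}\,f=\prod_{j\bmod\ell}f\big((\tau+mj)/\ell\big).$$
Let $f'$ be the translate of $f$ by $\mathrm{diag}(\ell^{-1},1)$. The product $\mathrm{Nm}f\cdot V\sigma f'$ is the product of the $f\circ\alpha$ over the $\ell+1$ cosets $\Gamma(m)\alpha$ of integer matrices with determinant $\ell$ and $\alpha\equiv\mathrm{diag}(1,\ell)\pmod m$. It is thus the image of $f$ under a Hecke correspondence. Hence
$$\theta=\frac{\mathrm{Nm}f}{\sigma f}\cdot\frac{V\sigma f'}{f'^{\,\ell}}$$
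is a function on $X(m)$ whose divisor has the form $nE$.

Choose a prime of $\mathbb Q(\zeta_m)$ above $\ell$, and scale $f$ and $f'$ to have Gauss norm 1 there. This changes $\theta$ by a constant. On $q$-expansions, both fractions reduce to 1. So $E$ reduces to the zero divisor. Reduction is injective on the $n$-torsion of the Jacobian because $\ell\nmid n$. Thus $E$ is principal, and $\theta\otimes\frac1n=0$.

Apply $\Phi$ and use $\mathrm{Nm}\circ V=\ell$. This gives
$$(\mathrm{Nm}-\sigma)\Psi=0,\qquad\text{where }\Psi=\Phi(x)-V\Phi(x_\ell).$$
Write $\Psi=\Psi_0+V\Psi_1$, where $\Psi_0$ collects the factors with $\ell\nmid mr$. For those factors $\mathrm{Nm}\langle r,b\rangle=\langle r,\ell b\rangle=\sigma\langle r,b\rangle$. Therefore $(\ell-\sigma V)\Psi_1=0$. Since $n\Psi_1=0$, looking at the lowest term shows that $\Psi_1=0$. This is the assertion. ∎

**Proposition 11.** *If $x$ has level $m$ and $\nu_\ell\in U_\ell$ for each $\ell\mid m$, then*
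$$x\prod_{\ell\mid m}(\nu_\ell-1)\in W_0.$$

*Proof.* Call this element $y$. After replacing $m$ by a power of itself, $y$ also has level $m$. The element $\nu_\ell$ fixes $\langle r,b\rangle$ when $v_\ell(r)$ is large. The factors $\nu_\ell-1$ commute, so (R) shows that $c_y(r,b)=0$ whenever $v_\ell(r)$ is large for some $\ell\mid m$.

Write $r=k\rho$, where $k$ is a positive integer prime to $m$ and $\rho$ is a product of integer powers of primes dividing $m$. Only finitely many $\rho$ occur in $\Phi(y)$. By Lemma 10,
$$\Phi(y)=\sum_{k>0,\ (k,m)=1}V_k\phi_k,\qquad \phi_k=\sum_{\rho,b}c_{y_k}(\rho,b)\langle\rho,b\rangle .$$
Each $\phi_k$ is a finite sum depending only on $k\bmod m$. Since $-1$ acts trivially on $\mathcal F$, we have $y_{-k}=y_k\sigma_{-1}$. By (R), this gives $\phi_{-k}=\sigma_{-1}\phi_k$.

Finally,
$$\prod_{0<k'\equiv k\ (m)}V_{k'}\langle\rho,b\rangle=h\big(1_{\rho(k+m\hat{\mathbb Z})\times(b+\hat{\mathbb Z})}\big).$$
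The function on the right vanishes at $0$, and replacing $(k,b)$ by $(-k,-b)$ applies $\iota$ to it. Pairing the distinct residue classes $k$ and $-k$ gives $\Phi(y)\in(1+\iota)\mathbb U^0$. By Proposition 9, $y\in W_0$. ∎

## 5. Comparison of $W$ with $\mathbb U$

Define a $\mathbf G$-submodule containing $W_0$ by
$$W_1=\{y\in W:\ \Phi(y)\in\mathbb U\text{ and }\Phi(yg)=\Phi(y)g\text{ for all }g\in\mathbf G\}.$$
For $y\in W_1$, the element $\Phi(y)$ is fixed by $\iota$. So (4) and Proposition 9 show that $G$ acts trivially on $W_1/W_0$.

If $y\in W$ is $G_\ell$-invariant modulo $W_0$, let $o_\ell(y)\in H^1(G_\ell,\mathbb U)$ be the class of the cocycle $g\mapsto\Phi(yg-y)$.

**Lemma 12.** *If $o_\ell(y)=0$, then $y\in W_1$.*

*Proof.* Write $\Phi(yg-y)=ug-u$ for $g\in G_\ell$. Taking $g\in U_\ell$ shows that $\Phi(y)-u$ lies in $\mathbb P^{U_\ell}=0$. Any $g'\in\mathbf G$ normalizes $G_\ell$, and $\Phi$ is equivariant on $W_0$. So the pair $(yg',ug')$ satisfies the same relation, and $\Phi(yg')=ug'$. ∎

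**Lemma 13.** *Let $p\ne\ell$. An element of $W[p^\infty]$ fixed by $K_j$ is fixed by $\widetilde K_j$.*

*Proof.* By conjugation we may take $j=0$. For suitable $a$ and $m\ge3$ prime to $\ell$, the element comes from a character of $\Gamma(m\ell^a)$ invariant under $\mathrm{SL}_2(\mathbb Z/\ell^a)$. By (F5), it extends to a character of $\Gamma(m)$ of $p$-power order.

By good reduction, an inertia group at $\ell$ acts trivially on $\overline W_{\Gamma(m)}[p^\infty]$. It acts on $W$ through the $\sigma_a$ with $a\in\mathbb Z_\ell^\times$, and all such $a$ occur. These elements and $K_0$ generate $\widetilde K_0$. ∎

**Lemma 14.** *If $\ell$ is odd, then $o_\ell(y)=0$ whenever it is defined.*

*Proof.* We may assume $y$ has $p$-power order. Since $\#\mu(\mathbb Q_\ell)=\ell-1$, Proposition 7(a) lets us assume $p\ne\ell$. We work in $p$-primary parts throughout.

By Proposition 7(b), the cocycle of $y$ is the coboundary of some $u_j$ on $K_j$, for $j=0,1$. Its values are fixed by $\iota$, so $(\iota-1)u_j\in\mathbb U^{K_j}\cong D$. This element defines a class in $\hat H^{-1}(D)$.

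Let $g,g'\in G^\ell$. By Lemma 6(a), there is $w_j\in\mathbb U^{K_j}$ such that $u_j(g-1)-w_j$ is fixed by $\iota$. By (4), there is $z_j\in W_0$ with
$$\big(u_j(g-1)-w_j\big)(g'-1)=\Phi(z_j).$$
Put $y'=y(g-1)(g'-1)$. Its cocycle on $K_j$ is the coboundary of $\Phi(z_j)$. So $y'-z_j$ is fixed by $K_j$, and hence by $\widetilde K_j$ by Lemma 13. Therefore $\widetilde I$ fixes $z_0-z_1$, and Proposition 7(c) gives $o_\ell(y')=0$.

We have shown that $o_\ell(y)(g-1)(g'-1)=0$. By (P), the image of $o_\ell(y)$ in $\mathrm{Hom}(\mu(\mathbb Q_\ell),D)$ is $G^\ell$-invariant. But $D\cong\mathbb U^{K_0}\subset\mathbb P$ has no nonzero $G^\ell$-invariants, by Lemma 8 at any other prime. ∎

**Theorem 15.** *We have $2W\subset W_1$. Every element of $W$ fixed by $\mathrm{SL}_2(\mathbb Z_2)$ lies in $W_1$.*

*Proof.* By (P), an element that is $G_\ell$-invariant modulo $W_1$ is $G_\ell$-invariant modulo $W_0$. Lemmas 12 and 14 therefore give
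$$(W/W_1)^{G_\ell}=0\quad\text{for odd }\ell.\tag{6}$$

Let $\Sigma$ be a finite set of primes containing 2. Let $Q\subset W/W_1$ be the image of the classes having a level whose set of prime factors is $\Sigma$. It is a subgroup stable under $G_\ell$ for $\ell\in\Sigma$. By Proposition 11,
$$Q\prod_{r\in\Sigma}(\nu_r-1)=0\quad\text{for all }\nu_r\in U_r.$$

Take an odd $\ell\in\Sigma$. The subgroup $Q\prod_{r\ne\ell}(\nu_r-1)$ is $G_\ell$-stable and fixed pointwise by $U_\ell$. It is therefore fixed by all conjugates of $U_\ell$, hence by $G_\ell$. By (6) it is zero.

Removing the odd primes one at a time in this way, we find that $U_2$, and hence $G_2$, acts trivially on $Q$. As $\Sigma$ grows, $Q$ exhausts $W/W_1$. So $o_2(y)$ is defined for every $y\in W$. Since $\mu(\mathbb Q_2)=\{\pm1\}$, we have $o_2(2y)=0$, and Lemma 12 gives $2y\in W_1$.

The group $\mathrm{GL}_2(\mathbb Q_2)$ acts trivially on $D$ and on $\{\pm1\}$. By Proposition 7(a), it fixes $o_2(y)$. If $K_0$ fixes $y$, then $o_2(y)$ restricts to zero on $K_0$, and hence on its conjugate $K_1$. Proposition 7(c) gives $o_2(y)=0$, so $y\in W_1$. ∎

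**Lemma 16.** *If $y\in W_1$ and $\Phi(y)\in(\mathbb Q/\mathbb Z)[0]$, then $y=0$.*

*Proof.* The element $y$ is fixed by $\mathrm{SL}_2(\hat{\mathbb Z})$, and we may assume it has $p$-power order. For odd $p$, (F5) shows that $y$ comes from a character of $\mathrm{SL}_2(\mathbb Z)$. Such a character is trivial on $\Gamma(12)$, so $y=0$.

For $p=2$, let $\mathcal K$ be the closure of $\Gamma(4)$. Its 2-adic factor is a uniform group of dimension 3, so it has a presentation with three generators and three relations [DDMS, Ch. 4]. Using (F5) for the other factors, we get $\dim H^1(\mathcal K,\mathbb F_2)=3$ and $\dim H^2(\mathcal K,\mathbb F_2)\le3$.

The group $H^1(\mathcal K,\mathbb Q_2/\mathbb Z_2)$ is finite, because $\mathfrak{sl}_2(\mathbb Q_2)$ is perfect. Its quotient modulo 2 therefore has dimension 3 and fills $H^2(\mathcal K,\mathbb F_2)$. Hence $H^2(\mathcal K,\mathbb Q_2/\mathbb Z_2)=0$.

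By inflation–restriction, $y$ comes from $\overline W_{\Gamma(4)}$. Since $X(4)$ has genus zero, $y\in W_0$. Then $\Phi(y)\in\mathbb U^0$, which forces $y=0$. ∎

## 6. Proof of Theorem 1, part 1

**Lemma 17.** *The kernel of $W_H\to W$ lies in $W_{H,0}$.*

*Proof.* A kernel element has the form $g^n\otimes\frac1n$, with $g^n\in\mathcal F^H$ and $g\in\mathcal F$ of leading coefficient 1. Then $g$ has coefficients in $L$ and transforms by a character $\chi$ of $\hat\Gamma$.

Call a character of $\hat\Gamma$ *realized* if it is the character of a unit in $\mathcal F$ with coefficients in $L$. If $g'$ realizes $\chi$, then $g/g'\in\mathcal F^H$, and our element is $g'^n\otimes\frac1n\in W_{H,0}$. Realized characters form a group, so it suffices to realize each primary part of $\chi$.

*Some realized characters.* Let $\varepsilon$ be the character of $\mathrm{SL}_2(\mathbb Z)$ attached to $\eta^2$, so that $\varepsilon(T)=e(1/12)$. Let $\kappa_v$ be the character of the stabilizer of $v$ attached to the weight $-1$ form $\mathfrak k_v=g_v/\eta^2$. If $\alpha$ is the first coordinate of $v\gamma$ and $k\alpha\in\mathbb Z$, then (F2) gives
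$$\kappa_v(\gamma T^k\gamma^{-1})=e\big(k(\alpha^2-\alpha)/2\big).\tag{7}$$

Put $\kappa=\kappa_{(1/N,0)}$. By (7) and Lemma 3, the unit $g_{(j/N,0)}$ realizes $\varepsilon\kappa^{j^2}$ for $j=1,2,3$. So $\kappa^3$ and $\kappa^8$ are realized, and hence so are $\kappa$ and $\varepsilon$. We may therefore also use forms of weight $-1$, multiplying them by $\eta^2$.

For $d>1$, the realized character $\kappa_{(1/N,1/d)}\kappa^{-1}\kappa_{(0,1/d)}^{-1}$ has values $1,1,e(1/d)$ on $A,B,C$. By Lemma 3, it remains only to match the pair $(\chi(A),\chi(B))$. The character $\kappa$ gives the pair $(e(\frac{1-N}{2N}),1)$. For $1<k\mid N$, the form $\mathfrak k_{(0,1/k)}(d\tau/k)$ has coefficients in $\mathbb Q(\zeta_k)^+$ and gives the pair
$$\big(1,\ e(\tfrac{1-k}{2k})\big).\tag{8}$$
Here $e(\frac{1-k}{2k})$ has order $k$ for odd $k$ and order $2k$ for even $k$.

*Constraints on $\chi$.* Conjugation by $\mathrm{diag}(a,a^{-1})$ gives $\chi(A)^{a^2-1}=\chi(B)^{a^2-1}=1$ for $a\equiv1\pmod N$. For $a\equiv1\pmod M$, the element $\sigma_a$ fixes $g$ and $\sigma_a^{-1}B\sigma_a=B^{1/a}$. This gives $\chi(B)^{a^2-1}=1$ for these $a$ as well.

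Replace $\chi$ by its $p$-part. By Lemma 3, it factors through the $p$-adic factor of $\hat\Gamma$. If $p\nmid N$, it is a power of $\varepsilon$. Otherwise let $p^i\|N$ and $p^j\|\gcd(M,N)$.

- If $p$ is odd, then $\chi(A)^{p^i}=1$ and $\chi(B)^k=1$. Here $k=p^j$, except that $k=3$ when $p=3$ and $j=0$.
- If $p=2$ and $i\ge2$, then $\chi(A)^{2^{i+1}}=1$ and $\chi(B)^{2k}=1$, with $k=2^{\max(j,2)}$.

In both cases $k\mid N$ and $\mathbb Q(\zeta_k)^+\subset L$, so $\kappa$ and (8) suffice.

Finally let $p=2$ and $i=1$. Then $\chi(A),\chi(B)\in\mu_8$. The units $\eta(d\tau)/\eta(d\tau/2)$ and $\eta(\tau/N)/\eta(2\tau/N)$ are square roots of rescaled Siegel functions of level 2. They give the pairs
$$\big(e(dN/48),\,e(-1/24)\big)\quad\text{and}\quad\big(e(-1/24),\,e(dN/48)\big).$$
For even $d$, their 2-parts generate $\mu_8\times\mu_8$. For odd $d$, together with $\kappa$ they give all $(\alpha,\beta)\in\mu_8\times\mu_8$ with $\alpha^4=\beta^4$. Our pair satisfies this condition. Indeed, $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ are odd 2-adic powers of $A$ and $B$, and their product has order 4. ∎

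If $F\in\mathcal S^H$ vanishes at $0$, then $g_F$ has coefficients in $L$ and transforms under $\Gamma$ by a character of finite order. So a power of $g_F$ lies in $\mathcal F^H$. With Lemma 5, this gives
$$(1+\iota)(\mathbb U^0)^H\subset\Phi(W_{H,0}),\tag{9}$$
where $\Phi$ is applied to the image in $W$.

**Lemma 18.** *Suppose $x\in W_H$ has image $y\in W_1$ with $\Phi(y)\in(1+\iota)\mathbb U^H$. Then $x\in W_{H,0}$.*

*Proof.* By (9), we may subtract an element of $W_{H,0}$ so that $\Phi(y)\in(\mathbb Q/\mathbb Z)[0]$. Now apply Lemmas 16 and 17. ∎

Let $x\in W_H$ have image $y$. By Theorem 15, $2y\in W_1$. So $u=\Phi(2y)$ lies in $\mathbb U^H$ and is fixed by $\iota$. Then $\Phi(4y)=(1+\iota)u$, and Lemma 18 gives $4x\in W_{H,0}$. By (1), $4\mathcal T=0$. ∎

## 7. Proof of Theorem 1, part 2

Let $N$ be odd. Then $H\supset\mathrm{SL}_2(\mathbb Z_2)$, so $W_H$ maps into $W_1$ by Theorem 15. Thus $\Phi$ induces a map from $W_H$ to
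$$\mathcal A:=\hat H^0(\mathbb U^H)\cong\bigoplus_{k\text{ odd}}\Lambda^k\mathbb F_2^S.$$
It kills the divisible group $W_{H,0}$, and by Lemma 18 it gives an injection $\mathcal T\hookrightarrow\mathcal A$.

If a point becomes cuspidal on a congruence cover, its Kummer class lies in $W_0$ and so has zero image in $\hat H^0(\mathbb U)$. The injectivity in Lemma 6(b) therefore proves the last assertion of the theorem. It remains to show that $\mathcal T$ has codimension $s$ in $\mathcal A$.

**Step 1: an obstruction map.** Put
$$\Delta=\mathrm{SL}_2(\mathbb Z/N)=\prod_{\ell\mid N}\Delta_\ell,\qquad \mathcal X=\mathrm{Hom}(\Gamma(N),\mu_{2^\infty}).$$
The kernel $Z$ of $\mathcal X\to\overline W$ consists of the congruence characters. These factor through $\mathrm{SL}_2(\mathbb Z_2)$, so $Z=\langle\varepsilon^3\rangle\cong\mathbb Z/4$. Let $\overline{\mathcal X}=\mathcal X/Z\subset\overline W$.

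By (F5), the groups $\Delta$ and $\Delta_\ell$ have no cohomology in degrees 1 and 2 with trivial 2-primary coefficients. Also $\Gamma(N)$ is free and $H^2(\mathrm{SL}_2(\mathbb Z),\mu_{2^\infty})=0$. The Hochschild–Serre sequence gives $\mathcal X^\Delta=Z$, hence $\overline{\mathcal X}^\Delta=0$. It also gives an injection
$$H^1(\Delta,\overline{\mathcal X})[2]=H^1(\Delta,\mathcal X)[2]\hookrightarrow H^3(\Delta,\mu_{2^\infty})[2]=\bigoplus_{\ell\mid N}H^3(\Delta_\ell,\mathbb F_2).\tag{10}$$
Each summand has dimension at most 1. The $\ell$-component of a class depends only on its restriction to $\Delta_\ell$.

Represent $a\in\mathcal A$ by an element $u$ of 2-power order. Apply Lemma 6 and (9) to the group $\hat\Gamma(N)$, which is the case $d=N$, $M=\infty$. They show that, for $\gamma\in\Delta$,
$$u\gamma-u=\Phi(z_\gamma)\quad\text{for a unique }z_\gamma\in W_0\cap\overline{\mathcal X}.$$
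By (9), the class $\delta(a)\in H^1(\Delta,\overline{\mathcal X})$ of the cocycle $z$ depends only on $a$.

**Step 2: $\mathcal T=\ker\delta$.** Suppose $a$ comes from $x\in W_H[2^\infty]$, with image $y\in\overline{\mathcal X}$. Taking $u=\Phi(y)$ gives $z_\gamma=y\gamma-y$, so $\delta(a)=0$.

Conversely, suppose $z_\gamma=y\gamma-y$ with $y\in\overline{\mathcal X}$. The group $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q^{\rm ab})$ commutes with $\Delta$ and fixes each $z_\gamma$. Since $\overline{\mathcal X}^\Delta=0$, it fixes $y$. By (2) and Theorem 15, $y\in W_1$. Then
$$\Phi(y)-u\in\mathbb U^{\mathrm{SL}_2(\hat{\mathbb Z})}=(\mathbb Q/\mathbb Z)[0].$$
So $\Phi(y)$ represents $a$, and $H$ fixes $y$.

Lift $y$ to $x\in\mathcal X$. The group $\Gamma/\Gamma(N)$ has odd order, so it fixes $x$, and $x$ extends uniquely to an element of $\overline W_\Gamma[2^\infty]$. For $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/L)$ we have $x\sigma-x\in Z$. This character is trivial on $T^N$, because $\sigma$ preserves orders of vanishing at $\infty$. Since $\varepsilon^3(T^N)$ has order 4, we get $x\sigma=x$. By (2), $x\in W_H$, so $a\in\mathcal T$.

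**Step 3: $\delta$ has rank $s$.** By the last statement of Lemma 6(b), the components of $\delta$ in (10) vanish at primes outside $S$. So its rank is at most $s$.

Fix $\ell\in S$, and let $\Omega$ be the set of points of order $\ell$ in $(\mathbb Q/\mathbb Z)^2$. The group $H$ acts on $\Omega$ through an $\ell$-group. So there is an $H$-stable set $\Omega^+$ of representatives for $\Omega/\pm1$. Put
$$u_\ell=\sum_{v\in\Omega^+}[v]\otimes\tfrac12 .$$
Since $\sum_{v\in\Omega}[v]=0$ in $\mathcal S_{\mathbb Q_{>0}}$, this element is fixed by $\iota$ and defines a class $a_\ell\in\mathcal A$. It is fixed by $\Delta_r$ for $r\ne\ell$, so only the $\ell$-component of $\delta(a_\ell)$ can be nonzero. It therefore suffices to prove that $\delta(a_\ell)\ne0$.

Changing $\Omega^+$ changes $u_\ell$ by a sum of terms $\Phi(g_v\otimes\frac12)$. So we may compute this cohomology class with any set of representatives.

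Identify $\Delta$ with $\Gamma(4)/\Gamma(4N)$. Since $\varepsilon^3$ is trivial on $\Gamma(4)$, restriction gives a map
$$\overline{\mathcal X}\to\mathcal X'=\mathrm{Hom}(\Gamma(4N),\mu_{2^\infty}).$$
Let $\Pi$ be a Sylow 2-subgroup of $\Delta_\ell$. It is generalized quaternion, with unique involution $c=-1\in\Delta_\ell$. It acts freely on $\Omega$, and its order is the 2-part of $\ell^2-1$. So it has an odd number of orbits. Let $v_i$ be orbit representatives.

For a suitable $\Omega^+$, the element $u_\ell$ is the sum of the translates of $\sum_i[v_i]\otimes\frac12$ by coset representatives of $\langle c\rangle$ in $\Pi$. Connecting maps commute with corestriction. So the image of $\delta(a_\ell)$ in $H^1(\Pi,\mathcal X')$ is the corestriction of the class in $H^1(\langle c\rangle,\mathcal X')$ given by
$$c\longmapsto\xi=\sum_ig_{v_i}\otimes\tfrac12 .$$

This corestriction is injective. Indeed, $\Gamma(4)$ is free, so $\Delta$ acts freely on a finite graph with fundamental group $\Gamma(4N)$. The cochains of the graph give an exact sequence
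$$0\to\mu_{2^\infty}\to C^0\to C^1\to\mathcal X'\to0$$
with $C^0$ and $C^1$ induced. This identifies our map with corestriction $H^4(\langle c\rangle,\mathbb Z)\to H^4(\Pi,\mathbb Z)$. By periodicity [Br, VI.9], that is the injection $\mathbb Z/2\to\mathbb Z/|\Pi|$.

It remains to show that $\xi$ is not of the form $\xi'c-\xi'$. Lift $c$ to $\tilde c\in\Gamma(4)$. Every character $\xi'c-\xi'$ is trivial on $\tilde c^{\,2}\in\Gamma(4N)$.

Put $\psi=\prod_ig_{v_i}^{3\ell}$. By (7) and Lemma 3, each $\kappa_{v_i}^\ell$ is trivial on $\Gamma(\ell)$. So $\Gamma(\ell)$ acts on $\psi$ by an odd power of $\varepsilon^3$. In particular $\psi$ has level $4N$, and $\xi\in\mathcal X'$ is the character of $\sqrt\psi$. Now $-\tilde c\in\Gamma(\ell)$ and $\varepsilon^3(-\tilde c)=\varepsilon^3(-1)=-1$. Hence $\psi\circ\tilde c=-\psi$, and therefore
$$\sqrt\psi\circ\tilde c^{\,2}=-\sqrt\psi .$$
Thus $\xi(\tilde c^{\,2})=-1$, and $\delta(a_\ell)\ne0$.

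We conclude that
$$\dim_{\mathbb F_2}\mathcal T=\sum_{k\text{ odd}}\binom sk-s=\binom s3+\binom s5+\cdots.\qquad∎$$

**Proof of Corollary 2.** Take $M=\infty$. Part (a) follows from part 2 of Theorem 1, together with Takagi's formula [Ta], which says that the displayed number is the order of the cuspidal group of $X_1(p)$. Part (b) is part 1 with $d=N$.

For (c), Kummer theory shows that the extension is generated by radicals $f^{1/n}$ with $n$ odd and $f\otimes\frac1n\in W$. By part 1 this class lies in $W_0$, so $f$ is a unit times an $n$-th power. By part 2, $W/W_0$ has an element of order 2. Since $W_0$ is divisible, it lifts to an element of order 2 in $W$, which gives the required quadratic extension. ∎
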